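# Logarithmic magnetization of the disordered Heisenberg spin 1/2 chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** The magnetization of a random $XX$ chain without dimerization vanishes as $1/\ln^2 h$ in a low field $h$. The known proofs rest on free fermions. We prove the same law for an interacting system, the antiferromagnetic Heisenberg chain with strong but finite disorder, and we also prove the law $1/(T\ln^2T)$ for its susceptibility. A single amplitude governs both. The proof bounds the errors of the real space renormalization group within a random loop representation.

## I. INTRODUCTION

Disorder can make the magnetic response of a quantum spin chain singular. Lamas, Cabra, Grynberg and Rossini [1] studied $XX$ chains with nearest neighbor (NN) couplings of both signs. From the random walk argument of Ref. [2] they obtained $M\sim1/\ln^2h$ when there is no net dimerization. This is Dyson's singularity [3], and it is now a theorem: for independent identically distributed couplings the amplitude is $\mathrm{Var}\ln|J|$ [4]. The dimerized power law has also been treated rigorously [5].

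These results concern free fermions. For interacting chains, Ref. [1] relies on mean field numerics and on the real space renormalization group (RSRG) [6].

The RSRG replaces the strongest bond $J_2$ of a Heisenberg chain and its two neighbors by one bond $J_1J_3/2J_2$. Up to the factor 2, this erases the smallest slope of the landscape $\sum_i(-1)^i\ln J_i$ [7]. Fisher [8] solved the flow and predicted the logarithmic law for the Heisenberg chain. However, the step is uncontrolled when neighboring bonds are comparable, and this happens at every scale. Fisher's picture has been made rigorous for a classical random field chain [9]. To our knowledge it has not been proved for an interacting quantum chain.

Our purpose is to give such a proof. Consider the open chain

$$H=\sum_{i=1}^{N-1}J_i\left[\epsilon_i(S^x_iS^x_{i+1}+S^y_iS^y_{i+1})+S^z_iS^z_{i+1}\right]-h\sum_iS^z_i,\qquad J_i=e^{-w\xi_i}.\tag{1}$$

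This is the NN chain of Ref. [1] with the full Heisenberg interaction added. The signs $\epsilon_i=\pm1$ are arbitrary, and we remove them by rotations about the $z$ axis. The $\xi_i\ge0$ are independent and identically distributed, with variance 1 and all moments finite. Exponential $\xi_i$ give the usual ensemble $P(J)\propto J^{-1+1/w}$.

Let $M(h)$ be the ground state magnetization, normalized to 1 at saturation, and $\chi(T)$ the zero field susceptibility per site. Both are taken as $N\to\infty$, and either upper or lower limits may be used.

**Theorem.** *There is $w_0$, depending only on the law of $\xi$, such that for each $w\ge w_0$ there is a constant $\sigma>0$ for which, almost surely,*

$$M(h)=\frac{\sigma^2+o(1)}{\ln^2(1/h)}\quad(h\downarrow0),\qquad\chi(T)=\frac{\sigma^2+o(1)}{4T\ln^2(1/T)}\quad(T\downarrow0).\tag{2}$$

*Moreover $\sigma/w\to1$ as $w\to\infty$.*

Section II defines effective bonds through crossing probabilities in the loop representation of Aizenman and Nachtergaele [10]. Section III bounds the errors of decimation. Section IV keeps these errors from accumulating by measuring the effective bonds afresh at each scale. This induction follows the general pattern of multiscale analysis [11]. Section V derives (2), and Section VI gives the conclusions. Constants $C,\kappa>0$ depend at most on the law of $\xi$, except in Section V, where $w$ is fixed.

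## II. LOOP TREATMENT FOR NN SPIN 1/2 CHAINS

Draw bond $i$ as a vertical *column* in periodic imaginary time $[0,\beta]$. Its *color* is the parity of $i$, and $\bar c$ is the color opposite to $c$. Place Poisson marks on column $i$ at rate $J_i/2$. A mark cuts column $i$ and bridges columns $i\pm1$. A *$c$-path* runs along uncut parts of columns of color $c$ and across bridges between them.

The boundaries between clusters of the two colors are loops, and each loop gets weight 2. Call the resulting measure $\mathsf P$, with expectation $\mathsf E$. If $\mathcal N$ loops wind around the time direction, summing over the two spin states of each loop gives [10]

$$Z(\beta,h)/Z(\beta,0)=\mathsf E\cosh^{\mathcal N}(\beta h/2).\tag{3}$$

Each color forms a random cluster model with $q=4$, and the two are dual.

A *box* is $I\times W$, with $I$ an interval of columns and $W$ a time window. For an event in a box, $\mathsf P^-$ and $\mathsf P^+$ denote the infimum and supremum of its probability over boundary conditions. They bound its conditional probability given everything outside the box. An event is *$c$-increasing* if it is preserved by adding bridges and removing cuts for color $c$.

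We use the following standard facts [10,12], which pass to continuous time by discretization.

- **(F1)** The probability of a $c$-increasing event grows when more of the boundary is wired, and when the coupling of a $c$-column is lowered. Enlarging the box raises $\mathsf P^-$ and lowers $\mathsf P^+$. Such events are positively correlated (FKG), so $\mathsf P^-(E\cap E')\ge\mathsf P^-(E)\mathsf P^-(E')$.
- **(F2)** An explored $c$-path acts as a wired boundary for $c$ and a free one for $\bar c$. Wiring two wired arcs together changes probabilities by a factor of at most 4.
- **(F3)** Paths of opposite colors do not cross. A box has a vertical $c$-crossing unless a horizontal $\bar c$-crossing blocks it.
- **(F4)** The conditional rate of marks on column $i$ lies in $[J_i/4,J_i]$.

Let $V_c(I,W)$ be the event of a vertical $c$-crossing. An interval of odd length has the color of its end columns. For that color put $f(I,t)=\mathsf P^+(V_c(I,[0,t])\text{ fails})$.

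Let $I^c$ be $I$ with a column of coupling 1 added at each end that does not have color $c$. A *$c$-arch of height $t$* is a $c$-path in $I^c\times[0,t]$ joining the two bottom corners. Let $G(I)$ be the least $g\ge0$ such that, for each color, an arch of height $e^g$ has $\mathsf P^-\ge e^{-g}$. By (F1) and (F4), for adjacent $I,I'$,

$$G(I\cup I')\le G(I)+G(I'),\qquad G(\{i\})\le C+|\ln J_i|.\tag{4}$$

### Effective bonds

Fix a large parameter $\Lambda$. A *run* is a sequence of at least five adjacent intervals $I_j$ of odd length, called *pieces*, with a margin $u\ge\ln\Lambda$. All pieces except the first two and the last two are *resolved* and carry a time $t_j>0$.

Put $\hat I_j=I_{j-1}\cup I_j\cup I_{j+1}$. A *break* of $j$ in $W$ is the failure of $V_c(\hat I_j,W)$, where $c$ is the color of $I_j$. Define the *size* $\Gamma_j$ by

$$t_je^{-\Gamma_j}=\mathsf P^+(\text{break of $j$ in }W),\qquad|W|=t_j,\tag{5}$$

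computed in $\hat I_j\times3W$, where $3W$ is the concentric window three times as long. Thus $e^{-\Gamma_j}$ is an effective coupling, defined without perturbation theory.

For each resolved $j$ and $|i-j|\le2$ we require:

- **(R1)** An arch of $I_i$ of its own color and of height $t_je^{-5u}$ has $\mathsf P^-\ge e^{-u}$.
- **(R2)** $f(I_i,3t_j)\le1/2$.
- **(R3)** $f(I_j,t_j)\le e^ut_je^{-\Gamma_j}$.
- **(R4)** If $i$ is resolved, then $\Gamma_i\ge\max(0,\ln t_j+3u)$.

By (F4), single columns form a run with $u=\ln\Lambda$, $t_j=e^{-3u}$ and $\Gamma_j=|\ln J_j|+O(1)$. We call this run *microscopic*.

A *scheme* on $I$ is a possibly empty family of disjoint runs in $I$. Its *gaps* are the maximal intervals not covered by resolved pieces. If there are $m$ resolved pieces, its *cost* is

$$D=\sum_{\text{gaps }E}G(E)+\sum_{j\text{ terminal}}\big[G(I_j)+\Gamma_j+u\big]+(m+1)\ln\Lambda,\tag{6}$$

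where the terminal pieces are the first and last resolved pieces of each run. Costs are subadditive under concatenation.

Until Corollary 4 we assume

$$D+\sum_j(\Gamma_j+|\ln t_j|)\le\sqrt\Lambda.\tag{7}$$

All boxes below then have height at most $e^{C\sqrt\Lambda}$, and all probability bounds exceed $e^{-C\sqrt\Lambda}$. Events with $\mathsf P^+\le e^{-\Lambda/2}$ are therefore *negligible*.

Put $\tau_j=\frac12\min t_i$, the minimum being over resolved $i$ with $|i-j|\le1$.

**Lemma 1.** *Outside a negligible event, for every resolved $j$ and $|W|\ge\tau_j$, all vertical crossings of $\hat I_j\times W$ with the color of $I_j$ are connected within that box.*

*Proof.* Divide time into periods of length $\tau_j/2$, and these into slabs of height $2\tau_je^{-5u}$. By (R1), each slab contains arches of all three pieces, in their own colors, with conditional probability at least $e^{-3u}$. A period has no such slab with probability at most $\exp(-e^{2u}/5)$. A vertical crossing cannot meet the two outer arches, so it meets the middle one. ∎

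Definition (5) uses the most favorable boundary condition. The next lemma shows that the least favorable one gives the same rate up to a constant.

**Lemma 2.** *In $\hat I_j\times[0,3t_j]$, the event that $I_{j-1}$ and $I_{j+1}$ have vertical crossings of their own color which are connected to each other has $\mathsf P^-\ge t_je^{-\Gamma_j}/32$.*

*Proof.* Here "wired" and "free" refer to the color of $I_{j\pm1}$. A break is a path of this color joining the end columns of $\hat I_j$. Wire these columns together and fix the bottom boundary condition. Let $q_r^+$ and $q_r^-$ be the probability of a break in $W$ when the top, at distance $r$ above $W$, is wired or free, respectively.

Put $\delta=t_je^{-5u}$ and place the top at distance $r+\delta$. Let $\nu\in[q^-_r,q^+_r]$ be the probability when the top is wired to the sides over $I_{j\pm1}$ and free over $I_j$.

With a free top, both $I_{j\pm1}$ have arches hanging from the top, within depth $\delta$, with probability at least $e^{-2u}$. Explore those closest to the top. By (F1) and (F2), the conditional probability of a break is then at least $\nu$. Otherwise it is at least $q_r^-$.

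With a wired top, $I_j$ has such an arch with probability at least $e^{-2u}$. The conditional probability is then at most $\nu$, and otherwise at most $q_r^+$. Hence

$$q^+_{r+\delta}-q^-_{r+\delta}\le(1-e^{-2u})(q^+_r-q^-_r).$$

Iterate $\lfloor e^{5u}\rfloor$ times, and do the same at the bottom. Freeing the top and bottom thus changes (5) negligibly. If the two sides are also wired separately, a break still has probability at least $t_je^{-\Gamma_j}/8$.

Now take any boundary condition. By (R2), both vertical crossings exist with probability at least $1/4$. Explore the leftmost one in $I_{j-1}$ and the rightmost one in $I_{j+1}$. The measure between them dominates the one just considered, in which a break connects them. ∎

## III. DECIMATION WITH ERROR BOUNDS

Take a scheme on $I$ and a color $c$. The *landscape* rises by $\Gamma_j$ across each resolved piece of color $c$ and falls by $\Gamma_j$ across the others. Let $S$ be its total increment, $A$ its largest rise over a subinterval, and $B$ its largest fall. Put $U=C_0D$, with $C_0$ a large absolute constant.

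**Proposition 3.**

(a) *A $c$-arch of $I$ of height $e^{B+U}$ has $\mathsf P^-\ge e^{S-A-U}$.*

(b) *The failure of $V_c(I^c,[0,t])$ has $\mathsf P^+\le te^{-A+U}$ for $t\ge e^{B+U}$. It has $\mathsf P^+\le1/2$ for some $t\ge e^{A-U}$.*

(c) *A horizontal $c$-crossing of $I^c\times[0,t]$ has $\mathsf P^-\ge te^{-B-U}$ for $e^{A+U}\le t\le e^B$.*

*Proof.* If no resolved piece has color $c$, then $A=0$ and $B,G(I)\le D$, and the claims are immediate. Otherwise we decimate an alternating list of groups and links. Paths and crossings have color $c$, and geometric statements hold outside negligible events.

**Groups.** A group $X$ is a list $j_1<\dots<j_r$ of resolved pieces of color $c$, with numbers $s_2,\dots,s_r$. Let $\hat X$ be the smallest interval containing all $\hat I_{j_k}$. The size of $X$ is

$$a_X=\sum_k\Gamma_{j_k}-\sum_{k\ge2}s_k-2r\ln\Lambda.$$

For a single piece put $s(j)=u+\ln\max t_i$, over resolved $i$ with $|i-j|\le1$. For $r>1$ put $s(X)=\max s_k$. We shall always have $s_k\ge s(j_{k-1}),s(j_k)$ and $a_X\ge s(X)$. For a single piece the last inequality follows from (R4).

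For each $j$, cover an ambient time window by *standard windows* of length $t_j$. They have bounded multiplicity, and consecutive ones overlap by at least half. We maintain the following property for subwindows $W$.

> **(G)** If $|W|\ge e^{s(X)}$ and $V_c(\hat X,W)$ fails, then each $j_k$ has a break in a standard window $W_k$ meeting $W$, with $\mathrm{dist}(W_{k-1},W_k)\le8\Lambda e^{s_k}$.

For a single piece, (G) follows by chaining crossings with Lemma 1. Property (G) implies

$$\mathsf P^+(V_c(\hat X,W)\text{ fails})\le\tfrac12|W|e^{-a_X}\qquad(|W|\ge e^{s(X)}).\tag{8}$$

To see this, take $W$ as the ambient window. Call $W_k$ exceptional if $3W_k$ leaves $W$ or meets $3W_{k-1}$. Bound an exceptional break by (R3) in $I_{j_k}\times W_k$, and any other by (5) in $\hat I_{j_k}\times3W_k$. These boxes are disjoint, so the bounds multiply. For $k\ge2$ the sum over $W_k$ is at most

$$C\big[\Lambda e^{s_k}+e^u(t_{j_k}+t_{j_{k-1}})\big]e^{-\Gamma_{j_k}}\le C\Lambda e^{s_k-\Gamma_{j_k}}.$$

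The sum over $W_1$ is at most $C|W|e^{-\Gamma_{j_1}}$. This gives (8).

**Frames.** A *frame* of $X$ in $W$ is a connected subset of $\hat X\times W$ that contains, for $j=j_1$ and $j=j_r$, a vertical crossing of $\hat I_j$ over a subwindow of length $\tau_j$.

A frame is connected to every vertical crossing $\gamma$ of $\hat X\times W$. Indeed, if they do not meet, the frame lies on one side of $\gamma$, say the right. Then $\gamma$ crosses $\hat I_{j_1}$ over the corresponding subwindow, and Lemma 1 applies.

**Links.** A link of size $b$ between consecutive groups is a $c$-increasing event on which frames of the two groups are connected. It lies in the strip spanned by the groups, in a window $[0,t]$, and has $\mathsf P^-\ge te^{-b}$. In particular $t\le e^b$. The frame of each group $X$ must lie below time $e^{\max(s,s(X))}$, where $s$ is the last size decimated (initially $-\infty$).

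If $t<e^s\le e^b$, repeating the event in disjoint windows gives height $e^s$ and $\mathsf P^-\ge e^{s-b}/4$. We call this *amplification*.

**Initial list.** Each resolved piece of color $c$ is a group. Within a run, Lemma 2 links $j$ to $j+2$ with $b=\Gamma_{j+1}+\ln96$.

For consecutive groups $j,j'$ in different runs, let $E$ be the interval between $I_j$ and $I_{j'}$. Intersect the crossings (R2) and arches (R1) of these two pieces with an arch of $E$. This event has $\mathsf P^-\ge\frac14e^{-u-u'-G(E)}$. The same construction gives two *end links*, which join the bottom corners of $I^c$ to the first and last groups.

By (4), (6) and (R4), we can assign these links sizes with sum at most $CD$, so that every link adjacent to $j$ has size at least $s(j)$. The list of sizes therefore differs from the landscape by at most $CD$ in total.

For (a) and (b), end links are never decimated or amplified, and their bound is taken to be $\mathsf P^-\ge e^{-b}$.

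**Decimation.** Let $s$ be the smallest eligible size.

*(i) It belongs to a group $X$.* Amplify the adjacent links, of sizes $b_1,b_2$, to heights $t',t''\ge e^s$. Intersect them with $V_c(\hat X,[0,e^s])$, which has $\mathsf P^-\ge1/2$ by (8) and joins their frames of $X$. By FKG the probability is at least $t't''e^{-b_1-b_2}/64$. Since $t't''\ge e^s\max(t',t'')$, we may remove $X$ and obtain one link of size

$$b=b_1+b_2-s+\ln64.\tag{9}$$

The same formula holds if one link is an end link.

*(ii) It belongs to a link between $X$ and $Y$.* After amplification, $[0,e^s]$ contains a frame of $X\cup Y$ with $\mathsf P^-\ge1/4$. Hence every window of length $4\Lambda e^s$ contains one.

Cover $W$ by subwindows of length $8\Lambda e^s$ overlapping by at least half, or by $W$ itself if it is shorter. If $\hat X$ or $\hat Y$ is crossed vertically in each subwindow, the frames in the overlaps join these crossings. So a failure for $X\cup Y$ forces failures for both $X$ and $Y$ in one subwindow. This is (G) for the joined list with the new $s_k=s$, and

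$$a_{X\cup Y}=a_X+a_Y-s.\tag{10}$$

To update the other link of $X$, amplify it and intersect it with a frame of $X\cup Y$ in $[0,e^s]$ and with $V_c(\hat X,[0,e^s])$. Its size grows by at most $\ln64$. Do the same for $Y$.

Link sizes and the successive values of $s$ never decrease. Hence $s\ge s(X)$ whenever $X$ takes part in a step, as both steps require. Neither step assumes that neighboring sizes are well separated.

**Conclusion.** Apart from the constants, (9) and (10) erase the smallest slope of a landscape. (Adding $2\ln\Lambda$ to all sizes makes them nonnegative and commutes with both rules.) This preserves the total increment, and it preserves the largest rise as long as a group remains. The constants add up to at most $CD$.

Stop when one group $X$ is left. Then $|a_X-A|\le CD$, and the sizes of the end links add up to at most $A-S+CD$. Each decimated size was at most the size of some interior link, hence at most $B+CD$. The same bound holds for $s(X)$ and for the logarithms of all heights. Joining the end links by a vertical crossing of $\hat X$ gives (a), and (8) gives (b).

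For (c), treat the end columns of $I^c$ as groups of infinite size, for which any point of the column serves as a frame. The end links are now ordinary links. Bound (8) is never used for an infinite group. Decimate until one link is left. Its size is within $CD$ of $B$. Its height is at most $e^{A+CD}$, since each decimated size was at most that of a finite group. Amplification gives (c). ∎

**Corollary 4.** *Consider schemes on an odd interval $I$ with $\sum_j(\Gamma_j+|\ln t_j|+G(I_j))\le\Lambda^{1/4}$. With $R=\max(A,B)$,*

$$G(I)\le2R+CD,\qquad R\le2G(I)+CD.\tag{11}$$

*Any two such schemes satisfy*

$$|S-S'|\le C(D+D').\tag{12}$$

*Proof.* If a cost exceeds $\Lambda^{1/4}$ the claims are trivial, so Proposition 3 may be used. Part (a) gives the first inequality.

Repeated arches of the opposite color block a vertical crossing of height $3e^{2G(I)}$ or more with probability above $1/2$. So the second half of (b), applied to both colors, gives the second inequality.

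For (12), let $c$ be the color of $I$ and put $K=\Lambda^{1/3}$. Attach a microscopic run of eight columns to each end of $I$. Give them coupling 1, except for the middle column of color $c$, which gets $e^{-K}$. The cost grows by $O(\ln\Lambda)$, while $A=2K+S+O(1)$ and $B+U<K$. At $t=e^K$, apply (b) to one scheme and (c), with color $\bar c$, to the other. By (F3) they bound the same probability, so $S\le S'+C(D+D')$. Now exchange the schemes. ∎

## IV. RESULTS FOR THE DISORDERED CASE

Let $L$ be a power of 3, and let $\|\cdot\|$ be the $L^p$ norm over the disorder, with $p=2000$. We give each block of $L$ columns a scheme that depends only on its own couplings, with $\Lambda=(wL)^{20}$ and

$$\sum_j(\Gamma_j+|\ln t_j|+G(I_j))\le(wL)^3.\tag{13}$$

A scheme remains one when $\Lambda$ is lowered. Write $S_L,D_L,R_L,G_L$ for the quantities of the block, with its own color counted upward.

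**Proposition 5.** *There is $K_0$ such that, for large $w$, the schemes can be chosen with*

$$\|D_L\|\le K_0wL^{2/5}\quad\text{for all }L.\tag{14}$$

*Furthermore $\|S_L\|,\|R_L\|,\|G_L\|\le Cw\sqrt L$, and $\sigma_L=(\mathrm{Var}\,S_L/L)^{1/2}$ converges to some $\sigma\in[w/2,3w/2]$.*

*Proof.* We choose $K_0$, then a large length $L_0$, and then $w_0$.

**Short blocks.** For $L\le L_0$ use the microscopic run. Use the empty scheme instead if $L<5$ or if (13) fails; the effect of the latter event vanishes as $w\to\infty$. Only six couplings enter the cost, so $\|D_L\|\le Cw+CL\ln(wL)$. This gives (14) for large $w$, with $K_0$ independent of $L_0$. For $L\ge5$ we also have $\sigma_L/w\to\sqrt{1-4/L}$ as $w\to\infty$.

**Consequences of (14).** Adjacent blocks have opposite colors. Up to any scale for which (14) is known, (12) gives

$$S_{3L}=S_L^{(1)}-S_L^{(2)}+S_L^{(3)}+\mathcal E_L,\qquad\|\mathcal E_L\|\le CwL^{2/5},$$

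with independent copies $S_L^{(i)}$. Iterate this identity. The errors from any one scale are independent, identically distributed and summed with alternating signs. The Marcinkiewicz–Zygmund inequality therefore gives $\|S_L\|\le Cw\sqrt L$.

The identity also gives $|\sigma_{3L}-\sigma_L|\le CwL^{-1/10}$. For $w$ large depending on $L_0$, it follows that

$$|\sigma_L/w-1|\le CL_0^{-1/10}\le\tfrac12\qquad(L\ge\sqrt{L_0}).\tag{15}$$

Apply (11) to $n$ concatenated blocks and to each block separately. This yields $\|G_{nL}\|\le Cn^{1/p}\|G_L\|+Cnw\sqrt L$. Fix $n$, a power of 3, with $Cn^{1/p}\le\sqrt n/2$. Starting from (4) we obtain $\|G_L\|\le Cw\sqrt L$, and (11) bounds $R_L$. None of these constants depends on $L_0$.

**Regular cells.** Let $L>L_0$, and assume (14) at smaller scales. Let $\ell$ be the largest power of 3 not exceeding $L^{3/4}$, and put

$$\lambda=\ell^{1/1000},\qquad v=w\sqrt\ell,\qquad u=\lambda^2v,\qquad\Theta=\lambda^{10}v.$$

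The $L$-block consists of at most $5\ell^{1/3}$ blocks of length $\ell$. The alternating partial sums of their $S_\ell$ form the *block walk*. By the bounds above, it obeys Donsker's invariance principle uniformly in $w$ and $\ell$.

Collect the $\ell$-blocks into *cells* of $2\lceil\lambda^{21}\rceil$ blocks. A cell is *regular* if:

1. each of its blocks has $R,G\le\lambda v$ and $D\le\lambda w\ell^{2/5}$;
2. the walk has twelve successive stretches that alternately rise and fall by $4\Theta$, none containing an opposite move larger than $\Theta/4$;
3. the walk has fewer than $\lambda^2-1$ disjoint stretches with displacement $\Theta$ or more.

Condition 1 fails with probability at most $C\lambda^{21-p}$. The pattern in condition 2 appears in any $\lambda^{20}$ steps with probability at least $\kappa$. By Kolmogorov's inequality, each successive displacement by $\Theta/2$ takes at least $\kappa\lambda^{20}$ steps with conditional probability at least $1/2$. Conditions 2 and 3 thus fail with probability at most $Ce^{-\kappa\lambda}$. Altogether

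$$\mathrm{Prob}(\text{a cell is irregular})\le C\ell^{-1.9}.\tag{16}$$

**Choice of thresholds.** A point is a *$\theta$-minimum* if, on each side, the walk rises by $\theta$ before going below it. Define $\theta$-maxima likewise, and break ties by position [13]. These extrema alternate. The *slope* between consecutive ones has height at least $\theta$, stays between its end values, and contains no opposite move of size $\theta$. The *depth* of an extremum is the largest $\theta$ for which it is a $\theta$-extremum.

Call a cell *sound* if it and both its neighbors are regular. A sound cell has at most $\lambda^2$ extrema of depth at least $\Theta$, and at least ten of depth above $2\Theta$. Its depths below $2\Theta$ are determined by these three cells.

The range $[\Theta,2\Theta]$ contains $\lfloor\lambda^5/40\rfloor$ disjoint bands, each made of $\lceil\lambda^3\rceil$ sub-bands of width $20u$. By averaging, there is a nonrandom band such that a cell is sound and has a depth in this band with probability at most $C\lambda^{-3}$. Call such cells *resonant*.

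A cell is *good* if it is sound and is not the first of 3000 consecutive resonant cells. Resonances three cells apart are independent. So, apart from the two end cells, a cell fails to be good with probability at most $C\ell^{-1.9}$.

Consider a maximal stretch of good cells. Each maximal string of resonant cells in it has at most $3000\lambda^2<\lambda^3$ depths in the band, so some sub-band contains none. In that string, keep the extrema with depth above this sub-band. In the other cells, keep those with depth above the band.

Any five consecutive slopes between kept extrema lie in two adjacent cells. Hence there is $\theta\in[\Theta,2\Theta]$ such that all five have heights $z_i\ge\theta+20u$ and opposite moves smaller than $\theta$.

**The new runs.** Move each kept extremum by at most one block, so that each slope starts and ends with a block of the color for which it rises. These intervals are the new pieces.

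Apply Proposition 3 to the old schemes concatenated along a piece. Condition (7) holds, and $U\le C\lambda^{22}w\ell^{2/5}\le v$. For the color of the piece, $S$ and $A$ are within $C\lambda v$ of $z_i$, and $B\le\theta+C\lambda v$. Since $\lambda v\ll u$, we get

$$\mathsf P^-(\text{arch of height }e^{\theta+u})\ge e^{-u/5},\qquad f(I_i,t)\le te^{-z_i+u/10}\quad(t\ge e^{\theta+u}).\tag{17}$$

For a resolved piece $j$, take the $\theta$ of the five slopes centered at $j$ and put $t_j=e^{\theta+6u}$. Then (17) gives (R1) and (R2). It also gives $\Gamma_i\ge z_i-u/10$, and hence (R4).

For (R3), Proposition 3(c) shows that the opposite color crosses $I_j$ within time $t_j/2$ with probability at least $\frac12t_je^{-z_j-u/10}$. This event depends only on the marks in $I_j$. Given those marks, extend the crossing from its two endpoints by arches of $I_{j\pm1}$. This produces a break, so $\Gamma_j\le z_j+u/2+\ln2$. With (17), this proves (R3).

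Each good stretch is therefore a run. The requirements $u\ge20\ln(wL)$ and (13) hold for large $L_0$.

**The new cost.** Let $n_{\rm bad}$ count the cells that are not good. By (4) and (6),

$$D_L\le C\lambda^{22}v(1+n_{\rm bad})+\sum_{\ell\text{-blocks}}G\,\mathbf 1_{G>\lambda v}+C\ell^{1/3}\ln(wL).$$

The old costs do not appear here, because the new sizes are defined afresh by (5).

Bad cells have bounded dependence range and bounded expected number, so $\|n_{\rm bad}\|\le C$. By Rosenthal's inequality, the middle sum has norm at most $C(\ell^{1/3}\lambda^{1-p}+\ell^{1/(3p)})v\le C\lambda v$. Thus $\|D_L\|\le Cw\ell^{0.522}$. Since $L^{2/5}\ge\ell^{0.533}$, (14) follows for large $L_0$. ∎

## V. RESULTS FOR THE MAGNETIZATION

Fix $w\ge w_0$ and let $\Gamma=\ln\beta\to\infty$. Choose the largest $\ell$ with $2\lambda^{10}v\le\Gamma$, and define regular cells with $\Theta=\Gamma/2$. This changes $\Theta$ by a bounded factor, so (16) still holds. As $\Gamma^2\asymp\ell^{1.02}$, the fraction of columns in or near irregular cells is $o(\Gamma^{-2})$. Also $\lambda^2u=o(\Gamma)$.

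For Brownian motion with variance $\sigma^2$ per unit length, the $\theta$-extrema form a renewal process with mean spacing $\theta^2/\sigma^2$ [13]. For the block walk, their number is additive up to $O(1)$ under concatenation, and it has exponential tails as in condition 3. By the invariance principle and the law of large numbers, their density per column for $\theta\asymp\Gamma$ is

$$\rho(\theta)=(\sigma^2+o(1))/\theta^2.\tag{18}$$

We now compare $\mathcal N$ with this count. Fix a small $\varepsilon>0$.

**Lower bound.** Cut the walk at its $(1-\varepsilon)\Gamma$-extrema. Consider a slope in sound cells with height at least $(1+\varepsilon)\Gamma$. Estimate (17) applies with $\theta=(1-\varepsilon)\Gamma$.

Cover the time circle by four windows of length $\beta/2$ overlapping by half. With probability $1-o(1)$, the color of the slope crosses it vertically in each window and horizontally in each overlap. These crossings contain a winding cycle.

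A winding loop separates the cycles of two adjacent such slopes, since their colors differ. Every lower slope has an endpoint that is not a $(1+\varepsilon)\Gamma$-extremum. Hence (18) gives

$$\liminf_N\mathsf E\,\mathcal N/N\ge(1-C\varepsilon-o(1))\sigma^2/\Gamma^2.\tag{19}$$

**Upper bound.** Collect the cells into *zones* of $k\ge2$ cells, with $k$ fixed. Extend each zone by one cell on each side. Take $Q=\lfloor\beta^\varepsilon\rfloor$ disjoint time slabs of height $\beta^{1-\varepsilon}$.

Suppose all cells of an extended zone are regular. In any slab, except with conditional probability at most $3e^{-\Gamma/2}$, both of the following occur.

- Each added cell has a vertical crossing in a middle one of its twelve stretches. This follows from Proposition 3(b), since these stretches have height at least $2\Gamma$ and opposite moves at most $\Gamma/8$.
- All slopes between the $(1-2\varepsilon)\Gamma$-extrema of the extended zone have arches based at one common time. Indeed, there are at most $(k+2)\lambda^2$ slopes. By (17), one attempt succeeds with probability at least $\beta^{-o(1)}$ and takes time $\beta^{1-2\varepsilon+o(1)}$.

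A loop strand that starts in the zone and crosses the slab is confined between the two vertical crossings. It must pass through the chain of arches. It can do so only at a junction of two arches, and each junction admits one strand. The number of such strands is thus at most the number of extrema in the extended zone.

If the extended zone is irregular, or if these events fail, bound the number of strands by the number of sites in the zone, which is at most $\Gamma^3$.

Every winding loop crosses every slab. Averaging over the slabs gives

$$\mathcal N\le\mathcal N_0+\Gamma^3F/Q.$$

Here $F$ counts the failures over all regular extended zones and all slabs. The term $\mathcal N_0$ depends only on the couplings, and

$$\limsup_N\mathcal N_0/N\le(1+2/k)\,\rho((1-2\varepsilon)\Gamma)+o(\Gamma^{-2}).$$

Extended zones of even index are disjoint, and so are those of odd index. Each of the two parts of $F$ is therefore dominated by a binomial variable with parameters $NQ$ and $3e^{-\Gamma/2}$. By the Cauchy–Schwarz inequality, for $0<x\le\Gamma^3$,

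$$\ln\mathsf E\,e^{x\Gamma^3F/Q}\le Cx\Gamma^3e^{-\Gamma/2}N.$$

Combine this with (19) and Jensen's inequality. Since $\varepsilon$ and $k$ are arbitrary, as $N\to\infty$ and then $\Gamma\to\infty$,

$$\frac{\mathsf E\,\mathcal N}{N}=\frac{\sigma^2+o(1)}{\Gamma^2},\qquad\frac{\ln\mathsf E\,e^{x\mathcal N}}{xN}=\frac{\sigma^2+o(1)}{\Gamma^2},\tag{20}$$

uniformly for $0<x\le\Gamma^3$.

**Proof of the Theorem.** Differentiating (3) twice gives $\chi=\beta\,\mathsf E\,\mathcal N/4N$. With (20), this is the susceptibility law.

The limit $\phi(\beta,h)=\lim_N(\beta N)^{-1}\ln Z$ exists almost surely by subadditivity. It satisfies $0\le\phi(\beta,h)-\phi(\infty,h)\le(\ln2)/\beta$.

Given a small $h$, choose the large $\beta$ with $\beta h=\Gamma^3$. Then $\Gamma\sim\ln(1/h)$ and $1/\beta=o(h/\Gamma^2)$. Using $e^y/2\le\cosh y\le e^y$ in (3), we obtain from (20)

$$\int_0^hM(h')\,dh'=2\big[\phi(\infty,h)-\phi(\infty,0)\big]=\frac{(\sigma^2+o(1))\,h}{\ln^2(1/h)}.$$

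Since $M$ is nondecreasing, $M(h)$ lies between its averages over $[0,h]$ and $[h,2h]$. Both averages are $(\sigma^2+o(1))/\ln^2(1/h)$, which proves (2).

Finally, (2) shows that $\sigma$ does not depend on the choice of schemes. Since $L_0$ in (15) can be arbitrarily large, $\sigma/w\to1$. ∎

## VI. SUMMARY AND CONCLUSIONS

The logarithmic magnetization obtained for $XX$ chains in Ref. [1], and proved for free fermions in Ref. [4], survives the full Heisenberg interaction when the disorder is strong enough. This establishes the magnetization and susceptibility laws predicted for the random singlet phase [8], with the relation $M(h)/[4h\chi(T=h)]\to1$. At leading order, the interaction can only replace the variance $w^2$ of $\ln J$ by a renormalized value $\sigma^2$.

The theorem requires $w\ge w_0$, and we have not estimated $w_0$. It does not cover weak disorder, intermediate anisotropy, or the dimerized power law regime. Nor does it cover the frustrated next nearest neighbor chain of Ref. [1], for which the loop weights are not positive.
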